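\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Ancient anisotropic mean curvature flows]{Classification of ancient cylindrical solutions to anisotropic mean curvature flow in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study ancient solutions to anisotropic mean curvature flow in $\R^3$, for an arbitrary smooth uniformly convex norm. We show that a properly embedded solution whose blow-downs are Wulff cylinders is a Wulff cylinder, a translating bowl, or a compact convex oval. Up to translations and rescalings, there is exactly one bowl and one oval for each direction. No convexity, noncollapsing, or symmetry is assumed.
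\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\gamma$ be a norm on $\R^3$ which is smooth away from the origin and whose square is uniformly convex. A smooth family of properly embedded surfaces $M_t$ with unit normal $\nu$ moves by anisotropic mean curvature flow if its normal velocity is
\begin{equation}\label{flow}
-\gamma(\nu)\,H, \qquad H := \operatorname{div}_{M_t} D\gamma(\nu).
\end{equation}
This is the mean curvature flow of the normed space $(\R^3,\gamma^*)$, where $\gamma^*$ is the dual norm (see \cite{BP}). A solution is ancient if it exists on an interval $(-\infty,T)$. Our aim is to determine all ancient solutions which come out of a cylinder.

When $\gamma$ is Euclidean, the answer is known. Brendle and Choi \cite{BC} characterized the bowl soliton among noncompact convex noncollapsed solutions. Angenent, Daskalopoulos, and \v Se\v sum \cite{ADS1},\cite{ADS2} proved the uniqueness of the ancient oval of White \cite{White} and Haslhofer--Hershkovits \cite{HH}. Choi, Haslhofer, Hershkovits, and White \cite{CHH},\cite{CHHW} removed the convexity assumption: an ancient flow asymptotic to a round neck is the cylinder, the bowl, or the oval. This was the key step in their proof of the mean convex neighborhood conjecture for necks. Bamler and Lai \cite{BL1},\cite{BL2} extended the classification to all round cylinders, and Choi and Haslhofer \cite{CH} shortened the argument in the neck case.

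Much less is known for other norms. Gage \cite{Gage} showed that convex plane curves contract to the Wulff shape, and Bourni and Richards \cite{BR} classified the convex ancient curves lying in a strip. Cesaroni, Kr\"oner, and Novaga \cite{CKN} constructed bowls when the norm has a cylindrical symmetry which reduces the problem to an ODE. For surfaces and a general norm, we know of no earlier construction or classification of ovals, even among convex solutions. There is no counterpart of Huisken's monotonicity formula to work with, and there are no rotations. In particular, cylinders with different axes are not congruent, and nothing prevents a priori that the axis drifts as $t \to -\infty$.

Put $f := \frac12 (\gamma^*)^2$. For a unit vector $\omega$, let
\[s_\omega(x) := \min_{\zeta \in \R} f(x-\zeta\omega).\]
The surfaces $\{s_\omega=-t\}$ solve (\ref{flow}). They form the Wulff cylinder $\mathcal{C}_\omega$.

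\begin{definition}
An ancient solution is asymptotically cylindrical if every sequence $\lambda_i \to 0$ has a subsequence along which $\lambda_i M_{\lambda_i^{-2}t}$ converges to some Wulff cylinder, smoothly and with multiplicity one on compact subsets of $\R^3 \times (-\infty,0)$. The axis may depend on the sequence.
\end{definition}

We first construct the models.

\begin{theorem}\label{existence}
For each unit vector $\omega$, there exist a convex solution $\mathcal{B}_\omega$ which translates with velocity $-\omega$, and a closed, convex, centrally symmetric ancient solution $\mathcal{O}_\omega$. Both have $\mathcal{C}_\omega$ as their only blow-down. The diameter of $\mathcal{O}_\omega$ at time $t$ is $(2+o(1)) \sqrt{\kappa \, |t| \log |t|}$ as $t \to -\infty$, where $\kappa=\kappa(\omega)>0$ is given by (\ref{kappa}).
\end{theorem}

Our main result says that there are no other solutions.

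\begin{theorem}\label{classification}
Let $M_t$ be an asymptotically cylindrical ancient solution of (\ref{flow}). After a translation in space and time and a parabolic rescaling, $M_t$ agrees on its interval of existence with $\mathcal{C}_\omega$, $\mathcal{B}_\omega$, or $\mathcal{O}_\omega$ for some $\omega$.
\end{theorem}

Thus, up to these transformations, the bowls are parametrized by $S^2$ and the ovals by $\mathbb{RP}^2$. Call a closed convex ancient solution noncollapsed if $\limsup_{t \to -\infty} |t|^{-\frac12} \operatorname{dist}(0,M_t) > 0$. We obtain the following analogue of the theorem in \cite{ADS2}:

\begin{corollary}\label{convex.case}
A closed, convex, noncollapsed ancient solution of (\ref{flow}) with $|t|^{-\frac12} \operatorname{diam} M_t \to \infty$ as $t \to -\infty$ is one of the ovals $\mathcal{O}_\omega$, up to a translation and a parabolic rescaling.
\end{corollary}

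We make no claim about solutions with other blow-downs, or about other mobilities in (\ref{flow}).

The paper is organized as follows. In Section \ref{linear}, we study the linearized equation on a Wulff cylinder. Its solutions of at most quadratic growth form a seven-dimensional space. Four modes are unstable. The other three are neutral: one bends the cylinder, and two tilt its axis. In Section \ref{structure}, we prove curvature estimates for noncollapsed convex solutions. In Section \ref{apriori}, we show that an asymptotically cylindrical solution is dominated either by the slope along the axis or by the bending mode. The argument is a discrete form of the Merle--Zaag lemma \cite{MZ}.

Theorems \ref{existence} and \ref{classification} are proved in Section \ref{overview}. As in \cite{BL2} and \cite{CH}, we compare the given solution with a convex model. We use a device from \cite{ADS2} and \cite{BDS}: the free parameters are fixed by making certain modes of the difference vanish at one early time, and an ODE for the neutral modes then forces the difference to vanish. In our case the two tilting modes cannot be removed by a symmetry. Instead, we show that they would decay more slowly than the asymptotics allow.

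Two estimates are needed for this. The first, proved in Section \ref{tips}, shows that the difference cannot concentrate near the tips. It rests on one explicit barrier and requires no asymptotic analysis of the tips. The second, proved in Section \ref{neutral}, gives the ODE. We work with arrival times and weighted supremum norms throughout. Away from the neck, we use nothing about the given solution except the maximum principle.

\section{Wulff cylinders and the linearized equation}\label{linear}

Constants depend only on $\gamma$ and on the constants in the hypotheses. Put
\[P(p) := \gamma(p) \, D^2\gamma(p), \qquad \F[u] := \operatorname{tr}(P(Du) \, D^2u).\]
The matrix $P(p)$ is even and homogeneous of degree $0$, and its kernel is $\R p$. For $x \neq 0$, $P(Df(x))$ is the inverse of the metric $D^2f(x)$ on the plane $Df(x)^\perp$. If $Dv \neq 0$, the surfaces $\{v=-t\}$ solve (\ref{flow}) exactly when $\F[v]=1$. We then call $v$ an arrival function.

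We identify a solution with its track $\M \subset \R^3 \times \R$. Rescalings are denoted by
\[u^\sigma(x) := e^{-\sigma} u(e^{\frac\sigma2}x), \qquad \M^\sigma := \{(e^{-\frac\sigma2}x,e^{-\sigma}t): (x,t) \in \M\}.\]
Local extrema on $\M$ are always understood with respect to earlier or equal times. We use three standard facts.

(F1) If $G(x,t)$ is smooth, $DG \neq 0$, and $G|_\M$ has a local maximum, then $\partial_t G \geq \F[G]$ at that point. At a local minimum, $\partial_t G \leq \F[G]$. In particular, the Wulff spheres $\{f=-2t\}$ are barriers.

(F2) Locally, a solution is a graph satisfying $u_t = a^{jk}(Du) \, u_{jk}$, and the interior estimates of \cite{LSU} apply. Hence, convex solutions satisfy uniform local derivative estimates as long as they enclose a fixed ball. The difference of two graphs solves a linear parabolic equation. So if two solutions are smoothly close to a Wulff cylinder, the derivatives of the difference of their arrival functions are controlled by its supremum.

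(F3) A closed convex surface stays convex \cite{GGIS}, and by (F2) it stays smooth until the enclosed body loses its interior. By the Harnack inequality of Andrews \cite{Andrews} (see also \cite{BoL}), the support function of a closed convex solution starting at time $t_0$ is concave in $\sqrt{t-t_0}$. Letting $t_0 \to -\infty$, we see that a closed convex ancient solution has a convex arrival function.

\medskip

Fix $\omega$. We write $s=s_\omega$, and we let $z=z_\omega(x)$ be the minimizer $\zeta$ in the definition of $s(x)$. Away from the axis,
\[x = z\omega + \sqrt{2s} \, \xi(\theta), \qquad \xi(\theta) := D\gamma(\nu(\theta)),\]
where $\nu(\theta)$ is the unit vector in $\omega^\perp$ with angle $\theta$. Differentiating $\langle Df(\xi),\omega \rangle=0$ and $f(\xi)=\frac12$, we see that $\omega$, $\xi$, $\xi'$ are orthogonal for the metric $g=D^2f(\xi)$. Let $\D(\theta) := g(\omega,\omega)^{-1}$.

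For a function $T$ with $|T''|$ small, consider $\Psi(x) := \min_\zeta (f(x-\zeta\omega)+T(\zeta))$. Suppose that $\rho := \gamma^*(x-\zeta\omega)$ is positive at the minimizer, and put $g=D^2f(x-\zeta\omega)$. Then $D\Psi=Df$, $\langle Df,\omega \rangle = T'$, and $D^2\Psi = g - (g(\omega,\omega)+T'')^{-1} \, g\omega \otimes g\omega$. The tangential part of $\omega$ has squared length $g(\omega,\omega)-\rho^{-2} \, T'^2$. Therefore,
\begin{equation}\label{tube}
\F[\Psi] = 1 + \frac{T''+\rho^{-2} \, T'^2}{g(\omega,\omega)+T''}.
\end{equation}

Let us expand $\F[s+V] = 1+\LL V+Q(V,V)+\cdots$, where $Q$ is symmetric and bilinear. For $T=\eps\zeta$, we have $\Psi = s+\eps z-\frac12 \eps^2 \D+O(\eps^3)$. Thus (\ref{tube}) gives
\begin{equation}\label{Qzz}
\LL z = 0, \qquad Q(z,z) = \frac{\D}{2s} + \frac12 \, \LL \D.
\end{equation}
Functions independent of $z$ correspond to plane curves. The support function of such a curve satisfies $h_t = -\bar\gamma \, (\bar\gamma+\bar\gamma'')/(h+h'')$, where $\bar\gamma(\theta) := \gamma(\nu(\theta))$. We linearize this at $h=\sqrt{-2t} \, \bar\gamma$. Using $\LL z=0$ and the orthogonality of $\omega$ and $\xi'$, we obtain
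\[\LL V = V_s + \frac{1}{2s} \, \Delta V + \D \, V_{zz}, \qquad \Delta\psi := \frac{(\bar\gamma^2 \psi')'}{\bar\gamma \, (\bar\gamma+\bar\gamma'')}.\]
The operator $\Delta$ is symmetric for the measure $\bar\gamma \, (\bar\gamma+\bar\gamma'') \, d\theta$. We write $\overline{\psi}$ for the mean value with respect to this measure.

\begin{lemma}\label{gap}
The eigenvalues of $-\Delta$ satisfy $\mu_0=0$, $\mu_1=\mu_2=1$, and $\mu_3>2$.
\end{lemma}

\textbf{Proof.}
The functions $\langle \nu(\theta),p \rangle/\bar\gamma$ have eigenvalue $1$ and two zeros, so $\mu_1=\mu_2=1$. Since the coefficients are $\pi$-periodic, $\mu_3$ has a $\pi$-periodic eigenfunction $\psi$ (see \cite{CL}, Chapter 8). Let $L$ and $K$ be the symmetric convex bodies with support functions $\bar\gamma$ and $\bar\gamma \, (1+\eps\psi)$. Their mixed areas satisfy $V(K,L)=V(L)$ and $V(K) = (1+\eps^2 (1-\mu_3) \overline{\psi^2}) \, V(L)$.

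Bonnesen's inequality (\cite{BLYZ}, Lemma 4.1) states that $V(K)-2\lambda V(K,L)+\lambda^2 V(L) \leq 0$ for $\lambda$ between the inradius and the outradius of $K$ relative to $L$. By symmetry, these radii are $1+\eps \min\psi$ and $1+\eps \max\psi$. Hence $\max \psi^2 \leq (\mu_3-1) \, \overline{\psi^2}$. As $\psi^2$ is not constant, $\mu_3>2$. \\

We fix $\delta \in (0,\frac14)$ such that $2+4\delta<\mu_3$ for all $\omega$. By Lemma \ref{gap}, there is a unique solution of $\LL\Phi=0$ of the form $\Phi = z^2+s \, \varphi(\theta)$. For $p \perp \omega$, let $\Theta_p := z \, \langle Ds,p \rangle$. We define
\[\V_+ := \operatorname{span}\{1,\, z,\, \langle Ds,p \rangle\}, \qquad \V_0 := \operatorname{span}\{\Phi,\, \Theta_p\}, \qquad \V := \V_+ \oplus \V_0.\]
The elements of $\V$ are locally Lipschitz on $\R^3$ and solve $\LL V=0$. Those of $\V_0$ are homogeneous of degree $2$; we call them neutral.

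\begin{proposition}\label{liouville}
Suppose that $\LL V=0$ and $|V| \leq C s^{1+2\delta} (1+z^2/s)^m$ on $\{s>s_0\}$, where $s_0,m>0$. Then $V \in \V$.
\end{proposition}

\textbf{Proof.}
The equation is parabolic with time $-s$. By interior estimates, $|V_{zzz}| \leq C S^{2\delta-\frac12-m} (S+z^2)^m$ on $\{s=S\}$. If $K$ is large, then $(S+z^2+K(S-s))^m$ is a supersolution for $s<S$. The maximum principle gives $|V_{zzz}| \leq CS^{2\delta-\frac12}$ at any fixed point. Letting $S \to \infty$, we obtain $V=V_0+V_1z+V_2z^2$, where $|V_k(\theta,s)| \leq Cs^{1+2\delta-\frac k2}$.

A solution independent of $z$ is a sum of terms $s^{\mu_j/2} \psi_j(\theta)$. So $V_2$ is constant, and we may subtract $V_2\Phi$. The remaining coefficients involve only $\mu_0$, $\mu_1$, $\mu_2$. \\

We end this section with two barriers. The second one plays the role of the elongated shrinkers in \cite{ADS1}.

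\begin{lemma}\label{outer}
For small $\eps>0$, there is a continuous function $G_\eps$ with $s-C\eps z^2 \leq G_\eps \leq (1+C\eps)s-\eps z^2$ such that $G_\eps+t$ has no local maximum on any solution.
\end{lemma}

\textbf{Proof.}
Take $T=-\eps\zeta^2$. Then $s-C\eps z^2 \leq \Psi \leq s-\eps z^2$, and $\F[\Psi] \geq 1-C\eps$ for $x \neq 0$ by (\ref{tube}). Let $G_\eps := (1+K\eps)\Psi$ with $K$ large, so that $\F[G_\eps]>1$. By (F1), a local maximum can only occur at $x=0$. But then a smooth surface through the origin would lie locally in the thin cone $\{s \leq C\eps z^2\}$, which is impossible. \\

\begin{lemma}\label{inner}
There is a constant $A$ with the following property. Given $\eps>0$ and $t_1 \in \R$, put $\tau=t_1-t$ and
\[q(\zeta,t) := \tau+\eps \, (A\tau-\tau^{-2}\zeta^6), \qquad E_t := \bigcup_\zeta \, \{x: f(x-\zeta\omega) \leq q(\zeta,t)\}.\]
If a solution is disjoint from $E_t$ at some time before $t_1$, then it satisfies $t+f(x) \geq t_1$ at all later times.
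\end{lemma}

\textbf{Proof.}
It suffices to exclude a first contact at a time $t<t_1$. At such a contact, the function $f(x-\zeta\omega)-q(\zeta,t)$ on $\M \times \R$ attains the minimum $0$. We have $q>0$ there, since a point $\zeta\omega$ with $q=0$ is interior to a neighboring ball.

Let $\rho=\sqrt{2q}$ and $g=D^2f(x-\zeta\omega)$. Orient $M_t$ by $Df$, and let $k$ be its second fundamental form multiplied by $\rho/\gamma(\nu)$. Then $\operatorname{tr}_g k=\rho H$. The second variation gives
\[k(Y,Y) \leq g(Y-\lambda\omega,Y-\lambda\omega)-\lambda^2 q_{\zeta\zeta}\]
for all tangent vectors $Y$ and all $\lambda \in \R$. By the first variation in $\zeta$, the normal part of $\omega$ has length $|q_\zeta|/\rho$. We take first $\lambda=0$, and then $\lambda=1$ with $Y$ the tangential part of $\omega$. Together with the variation in time, this yields
\[-q_t \leq \rho H \leq 1+\min\{1, \, C(\rho^{-2} q_\zeta^2+|q_{\zeta\zeta}|)\}.\]

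With $y=\zeta/\sqrt\tau$, we have $-q_t = 1+\eps A+2\eps y^6$. This exceeds $2$ if $\eps y^6 \geq \frac12$. If $\eps y^6 \leq \frac12$, the right hand side is at most $1+C\eps y^4$. For $A$ large, both cases are contradictory. \\

\section{Structure of noncollapsed convex ancient solutions}\label{structure}

\begin{definition}
Let $\K$ be the class of convex functions $v \in C^{1,1}(\R^3)$ such that $\{Dv=0\}$ has empty interior, and such that on $\{Dv \neq 0\}$ the function $v$ is smooth and satisfies
\[\F[v]=1, \qquad |D^kv| \leq C_k \, |Dv|^{2-k} \quad (k \geq 2).\]
Here, the $C_k$ are fixed large constants depending only on $\gamma$.
\end{definition}

Functions in $\K$ have Euclidean Laplacian at least $c>0$ almost everywhere. It follows that $\K$ is closed under locally uniform limits. It is also invariant under translations, rescalings, and addition of constants.

The next proof follows ideas of Wang \cite{Wang}, Bourni--Langford--Lynch \cite{BLL}, and Haslhofer--Kleiner \cite{HK} from the Euclidean case.

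\begin{proposition}\label{noncollapsing}
The arrival function $v$ of a closed, convex, noncollapsed ancient solution belongs to $\K$.
\end{proposition}

\textbf{Proof.}
\emph{Step 1.} Given $x_0$, let $\varrho(\tau)$ be the Euclidean inradius of $\{v \leq v(x_0)+\tau\} \cap B(x_0,\sqrt\tau)$. We claim that $\varrho(\tau) \geq c\sqrt\tau$. It suffices to show that $\varrho(\tau) \leq c\sqrt\tau$ implies $\varrho(4\tau) \leq \frac32 \varrho(\tau)$. Indeed, iterating would give $\varrho(\tau)/\sqrt\tau \to 0$ as $\tau \to \infty$, contrary to noncollapsing.

Suppose that this implication fails along a sequence $v_i$, normalized so that $x_0=0$, $v_i(0)=0$, $\tau=1$, and $\varrho_i(1) \to 0$. Let $K_t^i=\{v_i \leq -t\}$. A subsequence of the convex sets $\{(x,t): x \in K_t^i\}$ converges. The limit has empty interior and contains the negative $t$-axis. So it lies in $\Pi \times \R$ for a plane $\Pi$, say $\Pi=\{x_3=0\}$.

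We show that each slice of the limit at a time $t_1<0$ is all of $\Pi$. Suppose that it misses $q \in \Pi$. Let $\Pi'$ be the plane spanned by $q$ and $e_3$. For $i$ large and $t \in [t_1,0)$, the half circle in $\Pi'$ from $|q|e_3$ through $q$ to $-|q|e_3$ is disjoint from $K_t^i$. Its nearest point projection to $K_t^i \cap \Pi'$ is a boundary arc in $B(0,|q|)$ with total curvature at least $\frac\pi2$. This arc moves inward with speed at least $c$ times its curvature. Hence the area of $K_t^i \cap \Pi' \cap B(0,|q|)$ decreases at a definite rate. This is impossible, since the area at time $t_1$ tends to $0$.

Consequently, over compact subsets of $\Pi \times (-\infty,0)$, the set $K_t^i$ lies between a convex and a concave graph whose slopes tend to $0$. Its thickness $h_i$ is positive and jointly concave. The graph equation gives $0 \leq -\partial_t h_i \leq -C \, (\partial_1^2+\partial_2^2)h_i$. A subsequence of $h_i/h_i(0,-1)$ converges to a nonnegative concave function on $\Pi \times (-\infty,0)$. This limit is constant in space, and by the inequality it is also constant in time. Thus $\varrho_i(4)/\varrho_i(1) \to 1$, a contradiction.

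\emph{Step 2.} Let $x \in M_t$. Let $R$ be the largest radius such that the enclosed body meets $B(x,R)$ in a set containing a ball of radius $R/4$. By (F2), all derivatives are bounded near $(x,t)$ at scale $R$.

We claim that $HR \geq c$. Otherwise, we obtain a smooth limit with $R=1$ and $H=0$ at $(0,0)$. Its arrival sets form a convex set in space-time, so all of them lie in one half-space whose boundary passes through the origin. By the strong maximum principle, the limit is a static half-space or slab. A half-space contradicts the maximality of $R$, and a slab contradicts Step 1.

Since $\gamma(Dv)=H^{-1}$, we conclude that $|Dv|$ is comparable to $R$ and that $|D^kv| \leq C_k R^{2-k}$. Comparison with Wulff spheres gives $R^2 \leq C(v-\min v)$. So $Dv$ extends continuously by $0$ to the extinction set, which has empty interior. This completes the proof. \\

\begin{proposition}\label{ray}
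If $v \in \K$ is nonnegative and vanishes on the ray $\{\lambda\omega: \lambda \geq 0\}$, then $v=s_\omega$.
\end{proposition}

\textbf{Proof.}
As $\lambda \to \infty$, the functions $v(\cdot+\lambda\omega)$ decrease to some $u \in \K$ which is constant in the direction $\omega$. If $u$ vanished on a ray transverse to $\omega$, a second limit would give a function of one variable in $\K$, which is impossible. So the level sets of $u$ are cylinders over closed convex curves. These curves enclose area proportional to $|t|$. They also enclose discs of radius $c\sqrt{|t|}$, because $u \leq C|x|^2$. Hence their blow-downs are closed curves.

Gage \cite{Gage} proved that, for closed convex curves, the anisotropic isoperimetric ratio decreases along the flow and tends to its minimum, which is attained only by the Wulff shape. The ratio is constant on a blow-down, so it is minimal there. By monotonicity, it is minimal for $u$ at all times. Thus $u=s$, and $v \geq s$.

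If some level set $\{v=h\}$ with $h>0$ touches $\{s=h\}$, the two agree by the strong maximum principle. Then $v$ is constant in the direction $\omega$, and $v=u=s$. Suppose that this never happens. Fix $h$ small, and then $\eps$ small. Consider the part of the track where $t \geq -h$ and $|z| \leq 1$. On $|z|=1$, we have $G_\eps+t \leq C\eps h-\eps \leq -\frac\eps2$. The same bound holds at $t=-h$, where $t+s$ is strictly negative. By Lemma \ref{outer}, it holds everywhere on this part. But $(0,0)$ lies in the closure of the track, a contradiction. \\

Under the assumptions of Corollary \ref{convex.case}, every blow-down of the arrival function is a nonnegative element of $\K$ with unbounded sublevel sets. So it vanishes on a ray. By Proposition \ref{ray} and (F2), the solution is asymptotically cylindrical. Hence Corollary \ref{convex.case} follows from Theorem \ref{classification}.

\section{A priori estimates for solutions close to a cylinder}\label{apriori}

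Let $X := (1+|x|^2)^{\frac12}$. For a function $u$ and a solution $\M$, we define
\[\|u\| := \sup_{\R^3} \frac{|u|}{X^{2+\delta}}, \qquad \|\M-u\| := \sup_{(x,t) \in \M, \ t<0} \frac{|t+u(x)|}{X^{2+\delta}}.\]
If $\M$ is given by some $v \in \K$, we drop the restriction $t<0$, so that $\|\M-u\|=\|v-u\|$.

We write $\M_i \to \mathcal{C}_\omega$ for smooth convergence with multiplicity one on compact subsets of $\R^3 \times (-\infty,0)$. In that case, $\M_i$ has an arrival function $\tilde v_i$ on any given compact subset of $\{s>0\}$ when $i$ is large. Comparison with Wulff spheres shows that $t+s \to 0$ uniformly on bounded subsets of $\M_i \cap \{t<0\}$.

\begin{proposition}\label{linearization}
Suppose that $\M_i \to \mathcal{C}_\omega$, $\omega_i \to \omega$, $n_i \to 0$, and $\liminf t_i \geq 0$. Assume that $|t+s_{\omega_i}| \leq Cn_i X^{2+\delta}$ on $\M_i \cap \{t<t_i\}$. After passing to a subsequence, there exists $V \in \V$ such that
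\[t+s_{\omega_i}+n_iV = o(n_i)\]
uniformly on bounded subsets of $\M_i \cap \{t<t_i\}$.
\end{proposition}

\textbf{Proof.}
By (F2), a subsequence of $(\tilde v_i-s_{\omega_i})/n_i$ converges smoothly away from the axis. The limit $V$ lies in $\V$ by Proposition \ref{liouville}. It remains to treat points with $t \geq -h$, where $h$ is small. We drop the index $i$ and use coordinates adapted to $\omega_i$. After a bounded translation along the axis, we may assume that $z=0$ at the point in question. For $i$ large depending on $h$, we have
\begin{equation}\label{slice}
|t+s+nV(0)| \leq Cn \, (\sqrt h+|x|+|x|^3) \quad \text{on } M_{-h}.
\end{equation}

Let $\eps=K n/\sqrt h$ with $K$ large. We apply Lemma \ref{outer} in the region $\{|x| \leq 1, \, t \geq -h\}$, where $s \leq 2h$. On the lateral boundary, $|z| \geq c$ and $|t+s| \leq Cn$. On the initial slice, we use (\ref{slice}) and $|z| \leq \sqrt h+z^2/\sqrt h$. In both cases, $G_\eps+t \leq -nV(0)+Cn\sqrt h$. So this bound holds throughout the region, and at $z=0$ it gives $t+s \leq -nV(0)+Cn\sqrt h$.

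Next, we apply Lemma \ref{inner} with the same $\eps$ and $t_1=-nV(0)-K'n\sqrt h$. At time $-h$, writing $\zeta=\sqrt h \, y$, we have
\[q \leq h-nV(0)-n\sqrt h \, (K'-2AK+\tfrac14 K y^6).\]
The ball around $\zeta\omega$ lies in $\{s \leq q, \, |x| \leq C\sqrt h \, (1+|y|)\}$. By (\ref{slice}), it misses $M_{-h}$ if $K$ and then $K'$ are large. Since $f=s$ where $z=0$, we obtain $t+s \geq -nV(0)-Cn\sqrt h$ there.

Finally, $V=V(0)+O(\sqrt h)$ at these points, and $h$ is arbitrary. \\

We approximate solutions by the functions
\[u = s_\omega(\cdot-x_0)+t_0+b \, z_\omega+\alpha \, \Phi_\omega,\]
where $x_0 \perp \omega$, and $x_0,t_0,b,\alpha$ range over a small compact neighborhood of $0$. Note that $f \in C^{1,1}$, and that $z_\omega$ and $\Phi_\omega$ are Lipschitz in $\omega$ for the norm $\|\cdot\|$. Hence, if two sets of parameters tend to $(\omega,0,0,0,0)$, then
\begin{equation}\label{parameters}
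u'-u = -\Theta_{\omega'-\omega}-\langle Ds,x_0'-x_0 \rangle+(t_0'-t_0)+(b'-b) \, z+(\alpha'-\alpha) \, \Phi,
\end{equation}
up to an error whose norm is of lower order than the difference of the parameters. In particular, the parameters are determined in a Lipschitz way by the values of $u$ on $\{1 \leq s \leq 2, \, |z| \leq 1\}$, up to the sign of $(\omega,b)$.

Now let $\M$ be asymptotically cylindrical. We translate time so that it exists for all $t<0$. Then $|t| \leq CX^2$ on $\M \cap \{t<0\}$, and therefore $\min_\omega \|\M^\sigma-s_\omega\| \to 0$ as $\sigma \to \infty$. Let $(\omega_\sigma,x_\sigma,t_\sigma,b_\sigma,\alpha_\sigma)$ minimize $\|\M^\sigma-u\|$, with consistent signs. Let $\beta_\sigma$ be the minimum, and put $n_\sigma := |b_\sigma|+|\alpha_\sigma|+\beta_\sigma$. Then $x_\sigma$, $t_\sigma$, and $n_\sigma$ tend to $0$.

\begin{lemma}\label{step}
As $\sigma \to \infty$, we have $\beta_{\sigma-1} \leq e^{-\frac\delta2} \beta_\sigma+o(n_\sigma)$ and
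\begin{align*}
&|\omega_{\sigma-1}-\omega_\sigma|+|x_{\sigma-1}-e^{\frac12}x_\sigma|+|t_{\sigma-1}-e \, t_\sigma| \\
&\quad +|b_{\sigma-1}-e^{\frac12}b_\sigma|+|\alpha_{\sigma-1}-\alpha_\sigma| \leq C\beta_\sigma+o(n_\sigma).
\end{align*}
\end{lemma}

\textbf{Proof.}
Let $u$ be the minimizer at $\sigma$. Apply Proposition \ref{linearization} to $\M^\sigma$, translated by $x_\sigma$ and $t_\sigma$. Along a subsequence, $t+u+nV=o(n)$ on bounded sets, where $V \in \V$ and $n\|V\| \leq C\beta+o(n)$. By (\ref{parameters}), we can change the parameters by $C\beta+o(n)$ to obtain $u'$ with $\|u'-u-nV\|=o(n)$.

Then $t+u'=o(n)$ on bounded sets, and $|t+u'| \leq (\beta+o(n)) X^{2+\delta}+CnX^2$ everywhere. The rescaling from $\sigma$ to $\sigma-1$ multiplies $|x|^{2+\delta}$ by $e^{-\frac\delta2}$. This gives the first estimate. The second follows from (\ref{parameters}). \\

The same compactness argument applies to convex solutions which exist on $[-\Lambda,0)$ and become extinct at time $0$. For these, the error $o(n)$ is as small a multiple of $n$ as we wish, once $\Lambda^{-1}$ and $\min_\omega \|\M-s_\omega\|$ are small.

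\begin{proposition}\label{trichotomy}
One of the following holds as $\sigma \to \infty$ through the integers.
\begin{itemize}
\item[(a)] $\M \cap \{t<0\}$ is contained in a translate of a Wulff cylinder.
\item[(b)] For some $\omega$, we have $\|\M^\sigma-s_\omega(\cdot-x_\sigma)-t_\sigma-b_\sigma z\| = o(b_\sigma)$, where $b_\sigma>0$ and $|x_\sigma|+|t_\sigma|+b_\sigma = O(e^{-\frac\sigma3})$.
\item[(c)] $\beta_\sigma+|x_\sigma|+|t_\sigma|+|b_\sigma| = o(|\alpha_\sigma|)$, and $\alpha_{\sigma+1}/\alpha_\sigma \to 1$.
\end{itemize}
\end{proposition}

\textbf{Proof.}
If (a) fails, then $n_\sigma>0$ for all large $\sigma$. Fix a small $\eta>0$. By Lemma \ref{step}, the inequality $\beta \leq \eta \, (|b|+|\alpha|)$ passes from $\sigma$ to $\sigma-1$ when $\sigma$ is large. If it failed for all large $\sigma$, we would have $\beta_{\sigma-1} \leq (e^{-\frac\delta2}+o(1)) \, \beta_\sigma$, contradicting $\beta_\sigma \to 0$. Hence $\beta=o(|b|+|\alpha|)$.

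For every $\eta>0$, the inequality $|\alpha| \leq \eta \, |b|$ also passes from $\sigma$ to $\sigma-1$ when $\sigma$ is large. So $|\alpha_\sigma|/|b_\sigma|$ has a limit in $[0,\infty]$. By Lemma \ref{step}, this limit is $0$ or $\infty$.

In the first case, $b_{\sigma+1}/b_\sigma \to e^{-\frac12}$. Summing the increments gives $\omega_\sigma=\omega+o(b_\sigma)$, and (b) follows. In the second case, $\alpha_{\sigma+1}/\alpha_\sigma \to 1$ and
\[|x_{\sigma+1}|+|t_{\sigma+1}| \leq e^{-\frac12} \, (|x_\sigma|+|t_\sigma|)+o(|\alpha_\sigma|).\]
This implies (c). \\

\section{Overview of the proofs of Theorems \ref{existence} and \ref{classification}}\label{overview}

We now state the two main estimates and deduce the theorems from them.

\begin{proposition}\label{difference}
Let $v_i \in \K$, and let $\M_i$ be ancient solutions. Assume the following.
\begin{itemize}
\item[(i)] $v_i \to s_\omega$ and $\M_i \to \mathcal{C}_\omega$. For every sequence $\sigma_i \geq 0$, both $v_i^{\sigma_i}$ and $\M_i^{\sigma_i}$ subconverge to Wulff cylinders.
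\item[(ii)] For each $\sigma \geq 0$, there is a function $u=s_{\omega'}(\cdot-x_0)+t_0$ such that $\|v_i^\sigma-u\| \leq C \min_{|x|=1} |Dv_i^\sigma|$.
\end{itemize}
Let $N_i$ be the supremum of $|t+v_i| \, X^{-2-\delta}$ over $\M_i \cap \{t \leq -\frac14\}$, and suppose that $N_i>0$. Then a subsequence of $(\tilde v_i-v_i)/N_i$ converges smoothly on $\{s>\frac14\}$ to a nonzero element of $\V$.
\end{proposition}

The proof is given in Section \ref{tips}.

Fix seven points in $\{1<s<2\}$ at which evaluation is injective on $\V$. The same points work for all nearby axes. For a function $w$ defined at these points, let $I(w) \in \V$ be its interpolant, and let $I_+(w) \in \V_+$ and $I_0(w) \in \V_0$ be the components of $I(w)$. For $V \in \V_0$, let $a(V)$ be the coefficient of $\Phi$. Finally, put
\begin{equation}\label{kappa}
\kappa := 2 \, \overline{\D}.
\end{equation}

\begin{proposition}\label{ode}
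For each axis, there is a function $U=\Phi+\Theta_{\bar p}$, depending continuously on the axis, with the following property. Let $\omega_i \to \omega$, $\alpha_i \to 0$, and $0<N_i \leq C\alpha_i$. Let $v_i \in \K$ satisfy $\|v_i-s_{\omega_i}\| \leq C\alpha_i$. Let $\M_i$ be solutions which exist from time $-\alpha_i^{-2/\delta}$ on and satisfy $|t+v_i| \leq CN_iX^{2+\delta}$ for $t \leq -\frac14$. Suppose that $\M_i^{\sigma_i} \to \mathcal{C}_\omega$ whenever $0 \leq \sigma_i \leq \delta^{-1} |\log\alpha_i|$. Put $w_i := \tilde v_i-v_i$, and suppose that
\[(\tilde v_i+v_i-2s_{\omega_i})/\alpha_i \to A \in \V_0, \qquad w_i/N_i \to V \in \V_0\]
on $\{s>\frac14\}$. Then, with $I_0$ and $U$ taken relative to $\omega_i$,
\[I_0(w_i^1)-I_0(w_i) = -\alpha_i N_i \, \big( \kappa \, a(A) \, a(V) \, U+o(1) \big).\]
\end{proposition}

The proof is given in Section \ref{neutral}. We first use this result to control the drift of the axis.

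\begin{lemma}\label{drift}
There exists $\eta_0>0$ with the following property. Let $J$ be an interval of integers. Assume either that $\M$ is asymptotically cylindrical and $\min J$ is large, or that $\M$ is convex and $\M^\sigma$ exists from time $-|\alpha_\sigma|^{-2/\delta}$ on for $\sigma \in J$. Suppose that, on $J$,
\[0<|\alpha_\sigma| \leq \eta_0, \qquad \beta_\sigma+|x_\sigma|+|t_\sigma|+|b_\sigma| \leq \eta_0 \, |\alpha_\sigma|.\]
Let $\sigma_1=\max J$ if $\alpha>0$, and $\sigma_1=\min J$ if $\alpha<0$. Write $I_0(\tilde v^\sigma-s) = a_\sigma\Phi+\Theta_{p_\sigma}$ relative to the axis $\omega_{\sigma_1}$. Then, on $J$,
\[|\omega_\sigma-\omega_{\sigma_1}| \leq C|\alpha_\sigma|, \qquad \tfrac12 \leq a_\sigma/\alpha_\sigma \leq 2, \qquad c \leq a_{\sigma+1}^{-1}-a_\sigma^{-1} \leq C.\]
\end{lemma}

\textbf{Proof.}
Fix a large constant $K$, and move away from $\sigma_1$ as long as $|\omega_\sigma-\omega_{\sigma_1}| \leq K|\alpha_\sigma|$. By (\ref{parameters}), $(a_\sigma,p_\sigma)$ equals $(\alpha_\sigma,\omega_{\sigma_1}-\omega_\sigma)$ up to $o(|\alpha_\sigma|)$. Here, $o$ refers to the limit $\eta_0 \to 0$, and $\min J \to \infty$ in the first case. Proposition \ref{ode} with $v_i=s_{\omega_i}$ gives
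\begin{equation}\label{single}
(a_{\sigma+1},p_{\sigma+1})-(a_\sigma,p_\sigma) = -\kappa \, a_\sigma^2 \, \big( (1,\bar p)+o(1) \big).
\end{equation}
Thus $|a_\sigma|$ increases at each step, and $p_\sigma-\bar p \, a_\sigma$ changes by less than $|a_\sigma|$ does. Hence $|p_\sigma| \leq 2(|\bar p|+1) \, |a_\sigma|$. If $K$ was chosen large, this improves the assumed bound on $\omega_\sigma-\omega_{\sigma_1}$, and by Lemma \ref{step} we can take another step. The last assertion follows from (\ref{single}). \\

\begin{proposition}\label{asymptotics}
In case (c), there is a unit vector $\omega$ such that
\[\|\M^\sigma-s_\omega-(\kappa\sigma)^{-1} \, U\| = o(\sigma^{-1}) \qquad \text{as } \sigma \to \infty.\]
\end{proposition}

\textbf{Proof.}
The sign of $\alpha_\sigma$ is eventually constant. If it were negative, Lemma \ref{drift} would show that the negative numbers $a_\sigma^{-1}$ increase without bound. So $\alpha_\sigma>0$. Letting $\sigma_1 \to \infty$ in Lemma \ref{drift}, we find that $\omega_\sigma$ converges to some $\omega$, with $|\omega_\sigma-\omega| \leq C\alpha_\sigma$. Now (\ref{single}) holds relative to $\omega$ as $\sigma \to \infty$. It gives $a_\sigma=(1+o(1)) \, (\kappa\sigma)^{-1}$ and $p_\sigma=(\bar p+o(1)) \, a_\sigma$. This proves the assertion for integer $\sigma$, and the general case follows by rescaling. \\

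\textbf{Proof of Theorem \ref{existence}.}
As in \cite{White} and \cite{HH}, the oval will be a limit of elongated convex solutions.

\emph{Step 1: initial data.} For small $\eps>0$, let $F:=s+\eps\Phi$. The Hessians of $s$, $z$, and $s\varphi$ annihilate $\omega$, and that of $s$ is uniformly positive modulo $\omega$. So $D^2F \geq 0$ where $s \geq \frac12$ and $|z| \leq \eps^{-\frac12}$. Hence there is a smooth, centrally symmetric convex body which agrees with $\{F \leq 1\}$ for $|z| \leq \frac14 \eps^{-\frac12}$ and lies in $\{F \leq 1, \, |z| \leq \frac12 \eps^{-\frac12}\}$. Let $\M$ be its evolution, starting at time $-1$.

Comparison with a cylinder gives $t+s \leq C\eps$ on $\M$. Next, apply Lemma \ref{inner} centered at $z_0\omega$, with parameter $\eps'=K\eps(1+z_0^2)$ and $t_1=-K'\eps'$. If $K,K'$ are large and $\eps'$ is small, then $E_{-1}$ lies inside the initial body. This gives $t+s \geq -C\eps(1+z_0^2)$ at $z=z_0$. The same bound is trivial if $\eps'$ is not small. Thus $|t+s| \leq C\eps X^2$.

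By parabolic estimates up to the initial time, $(\tilde v-s)/\eps$ subconverges on $\{0<s \leq 1\}$ as $\eps \to 0$. The limit solves $\LL V=0$, has quadratic growth, and equals $\Phi$ on $\{s=1\}$. So it is $\Phi$. The barrier argument of Proposition \ref{linearization} shows that $t+F=o(\eps)$ uniformly on bounded subsets of $\M$. By symmetry, the origin lies in the extinction set, so the extinction time is $o(\eps)$. We translate it to $0$. Then $\|\M-F\|=o(\eps)$.

\emph{Step 2: the oval.} Central symmetry and (\ref{parameters}) give $|x_\sigma|+|b_\sigma| \leq C\beta_\sigma$. Evaluating at $(0,0)$ gives $|t_\sigma| \leq C\beta_\sigma$. Fix a small $\eta \ll \eta_0$, and then a small $\eta_1 \leq \eta_0$. By Step 1, we have $\alpha_\sigma=(1+o(1)) \, \eps$ and $\beta_\sigma=o(\eps)$ for each fixed $\sigma \leq 0$. By Lemma \ref{step}, the inequality $\beta_\sigma \leq \eta \alpha_\sigma$ persists as $\sigma$ decreases, as long as $\alpha_\sigma \leq \eta_1$. Each step changes $\alpha$ by at most $C\eta\alpha$.

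Let $\sigma_1$ be the integer part of $4\delta^{-1}\log\eps$. For $\sigma_1 \leq \sigma \leq 0$, we obtain $\eps^{\frac32} \leq \alpha_\sigma \leq \eps^{\frac12}$. In particular, $\omega_{\sigma_1} \to \omega$ as $\eps \to 0$. From $\sigma_1$ on, Lemma \ref{drift} applies inductively. So $\alpha_\sigma$ first exceeds $\eta_1/2$ at some $\sigma_2<\sigma_1$, and $\sigma_1-\sigma_2 \to \infty$ as $\eps \to 0$. For $0 \leq j \leq \sigma_1-\sigma_2$, the number $\alpha_{\sigma_2+j}$ is comparable to $(1+j)^{-1}$. Hence, with constants depending on $\eta_1$,
\[\|\M^{\sigma_2+j}-s_{\omega_{\sigma_1}}\| \leq \frac{C}{1+j}, \qquad \tilde v^{\sigma_2+j} \geq \frac{c}{1+j} \quad \text{on } \{|x|=1\}.\]
Here we have used that $s+\alpha\Phi \geq c\alpha$ on the unit sphere. By (F2), the solutions $\M^{\sigma_2}$ subconverge to a convex, centrally symmetric ancient solution $\mathcal{O}_\omega$. The first estimate shows that its blow-down is $\mathcal{C}_\omega$. The second shows that its time slices are compact.

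Let $v$ be its arrival function, normalized so that $\min v=v(0)=0$. By Proposition \ref{noncollapsing}, $v \in \K$. Compactness excludes case (a), and symmetry excludes case (b). So Proposition \ref{asymptotics} applies, and on the unit sphere
\begin{equation}\label{shape}
v^\sigma = (1+o(1)) \, \big( s+(\kappa\sigma)^{-1}z^2 \big).
\end{equation}
This gives the formula for the diameter.

\emph{Step 3: the bowl.} Let $\alpha=(\kappa\sigma)^{-1}$. The functions $(v^\sigma-s)/\alpha$ are convex along lines parallel to $\omega$, and they converge locally uniformly to $U$. Hence $\partial_\omega v^\sigma/\alpha \to \partial_\omega U$ locally uniformly. Let $y_\sigma$ minimize $v^\sigma$ on the plane $\langle x,\omega \rangle=1$. Then $y_\sigma \to \omega$, and $Dv^\sigma(y_\sigma)$ is parallel to $\omega$. Since $\partial_\omega U(\omega)=2$, the functions
\[(2\alpha)^{-2} \, \big( v^\sigma(y_\sigma+2\alpha x)-v^\sigma(y_\sigma) \big)\]
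subconverge to some $v_B \in \K$ with $\partial_\omega v_B \equiv 1$. This defines $\mathcal{B}_\omega$. Every blow-down of $v_B$ is nonnegative and vanishes on the axis, so it equals $s_\omega$ by Proposition \ref{ray}. Since $\partial_\omega v_B^\sigma = e^{-\frac\sigma2}$, the bowl is in case (b), with $b_\sigma=(1+o(1)) \, e^{-\frac\sigma2}$. This completes the proof of Theorem \ref{existence}. \\

\textbf{Proof of Theorem \ref{classification}.}
It suffices to show that $M_t$ is contained in a translated and rescaled model for $-t$ large. Indeed, the model is connected, so the two then agree at those times. To pass to later times, let $d$ be the signed distance to the model. On compact time intervals the model has bounded geometry, so $|\partial_t d-\F[d]| \leq C|d|$ in a uniform neighborhood. By comparison with Wulff spheres, $M_t$ stays in this neighborhood for a definite time. For $K$ large, (F1) shows that $|d| \, e^{-Kt} X^{-1}$ cannot have a positive maximum on $\M$. So $d$ remains zero.

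This settles case (a). In the other two cases, we suppose that $M_t$ is not contained in any such model for $-t$ large. We fix a large integer $\sigma_*$. Below, $o(1)$ denotes a quantity which tends to $0$ as $\sigma_* \to \infty$, uniformly in $k \geq 0$.

\emph{Case (b).} Let $b=b_{\sigma_*}$. A translate $\M'$ of $\M^{\sigma_*}$ by $o(1)$ has arrival function $\tilde v = s+b \, (z+o(1))$ on compact subsets of $\{s>0\}$. A rescaling of $v_B$, translated by $o(1)$, gives a function $v_0$ with the same expansion. For small $c_1,c_2 \in \R$ and $c' \perp \omega$, let $v:=v_0^{c_1}(\cdot+bc')+bc_2$. Then
\[b^{-1} \, I_+(\tilde v-v) \to (1-e^{-c_1/2}) \, z-\langle Ds,c' \rangle-c_2,\]
uniformly in the parameters. The limit has a nondegenerate zero at the origin. By degree theory, we can choose parameters of size $o(1)$ such that $I_+(\tilde v-v)=0$.

Let $w=\tilde v-v$. For each integer $k \geq 0$, let $N_k>0$ be the supremum in Proposition \ref{difference} for the pair $\M'^k$, $v^k$. That proposition applies along any sequence with $\sigma_* \to \infty$. Condition (ii) holds because both sides are comparable to the constant slope $\partial_\omega v^\sigma$, or the left side is smaller. We conclude that
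\begin{equation}\label{first.order}
C^{-1}N_k \leq |I(w^k)| \leq CN_k, \qquad I(w^{k+1}) = I(w^k)^1+o(N_k).
\end{equation}
The rescaling $V \mapsto V^1$ fixes $\V_0$, and it contracts $\V_+$ by the factor $e^{-\frac12}$ in a suitable norm. Since $I_+(w)=0$, induction on $k$ gives
\begin{equation}\label{dominates}
|I_+(w^k)| \leq o(1) \, |I_0(w^k)| \qquad \text{for all } k \geq 0.
\end{equation}
Hence $|I_0(w^{k+1})| \geq (1-o(1)) \, |I_0(w^k)|>0$. But for fixed $\sigma_*$, both solutions converge to $\mathcal{C}_\omega$ at the rate $e^{-\frac k3}$. This is a contradiction.

\emph{Case (c).} Let $\omega$ be the axis from Proposition \ref{asymptotics}. Let $v$ be the arrival function of $\mathcal{O}_\omega^{\sigma_*}$, and put $\alpha=(\kappa\sigma_*)^{-1}$. For small $c_1,c_2,c_3 \in \R$ and $c' \perp \omega$, let $\M'$ be the translate of $\M^{\sigma_*/(1+c_1)}$ with arrival function
\[\tilde v^{\sigma_*/(1+c_1)}(\cdot+c_2\omega+\alpha c')+\alpha c_3.\]
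Let $w$ be the difference of this function and $v$. By Proposition \ref{asymptotics},
\[\alpha^{-1} w \to (1+c_1) \, U(\cdot+c_2\omega)-U+\langle Ds,c' \rangle+c_3.\]
The part of the limit which is linear in the parameters is $c_1U+c_2 \, (2z+\langle Ds,\bar p \rangle)+\langle Ds,c' \rangle+c_3$. By degree theory, we can choose parameters of size $o(1)$ such that $I_+(w)=0$ and $a(I_0(w))=0$.

Put $\sigma=\sigma_*+k$. The translations decay exponentially in $k$. So both $v^k$ and $\M'^k \cap \{t \leq -\frac14\}$ are within $o(\sigma^{-1})$ of $s+(\kappa\sigma)^{-1}U$ in the weighted norm. In particular,
\begin{equation}\label{decay}
N_k = o(\sigma^{-1}).
\end{equation}
By convexity and (\ref{shape}), $|Dv^k| \geq v^k \geq c\sigma^{-1}$ on the unit sphere. Thus Proposition \ref{difference} applies, and we again obtain (\ref{first.order}) and (\ref{dominates}).

By (\ref{dominates}), every limit of $w^k/N_k$ is neutral. So Proposition \ref{ode} applies with $\alpha_i=(\kappa\sigma)^{-1}$ and $A=2U$. Writing $I_0(w^k)=a_kU+\Theta_{q_k}$, we obtain
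\[a_{k+1} = \Big( 1-\frac2\sigma \Big) a_k+\frac{o(N_k)}{\sigma}, \qquad q_{k+1} = q_k+\frac{o(N_k)}{\sigma}.\]
Here, $N_k$ is comparable to $|a_k|+|q_k|$. We have $a_0=0$, and hence $q_0 \neq 0$. By induction, $|a_k| \leq |q_k|$ and $|q_{k+1}| \geq (1-\frac{1}{2\sigma}) \, |q_k|$ for all $k$. Therefore, $\liminf_{k \to \infty} \sigma^{\frac12} |q_k|>0$ for fixed large $\sigma_*$. This contradicts (\ref{decay}), and completes the proof of Theorem \ref{classification}. \\

\section{Estimates near the tips and proof of Proposition \ref{difference}}\label{tips}

Let $v \in \K$ and $r:=\gamma(Dv)$. Let $\LL_v = P^{jk}(Dv) \, \partial_j\partial_k+b^k\partial_k$ be the linearization of $\F$ at $v$. By the definition of $\K$, we have $|b| \leq Cr^{-1}$ and $|D^kr| \leq Cr^{1-k}$. Differentiating $\F[v]=1$ gives $\LL_v(\partial_k v)=0$. Consequently,
\begin{equation}\label{speed}
\LL_v r = r^{-1} \operatorname{tr} \big( (P \, D^2v)^2 \big) \geq \frac{1}{2r},
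\end{equation}
because $P \, D^2v$ has real eigenvalues, rank at most $2$, and trace $1$.

Where $0<r \leq X$, we obtain
\[\LL_v X^{2+\delta} \leq C \, r^{-1}X^{1+\delta}, \qquad \LL_v(rX^{1+\delta}) \geq \tfrac12 \, r^{-1}X^{1+\delta}-CX^\delta.\]
We choose $K$ large, then $c_1 \leq (2K)^{-1}$ small, and define
\[B := X^{1+\delta} \, \big( X-K \min\{r,c_1X\} \big).\]
Then $\frac12 X^{2+\delta} \leq B \leq X^{2+\delta}$. On $\{0<r<c_1X\}$, we have
\begin{equation}\label{barrier}
\LL_v B \leq -r^{-1}X^{1+\delta}, \qquad r^{-1}|DB|+|D^2B| \leq C \, r^{-1}X^{1+\delta}.
\end{equation}

\begin{lemma}\label{maximum}
There exists $\eta>0$ with the following property. Suppose that $|t+v|/B$ attains a positive maximum over $\M \cap \{t \leq -\frac14\}$, where $\M$ is ancient. At that point, either $r \geq c_1X$ or $|t+v| \geq \eta \, rX$.
\end{lemma}

\textbf{Proof.}
Let $\lambda$ be the maximum, and suppose that both inequalities fail. Then $E:=\lambda \, r^{-1}X^{1+\delta}$ is at most $2\eta$. By (\ref{barrier}),
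\[\F[v+\lambda B] \leq 1-E+CE^2<1, \qquad \F[v-\lambda B] \geq 1+E-CE^2>1\]
if $\eta$ is small. On the other hand, either $t+v+\lambda B$ has a local minimum at this point, or $t+v-\lambda B$ has a local maximum. This contradicts (F1). \\

We now prove Proposition \ref{difference}. By (i), we have $|t|+|v_i| \leq CX^2$ on $\M_i \cap \{t \leq -\frac14\}$, and $N_i \to 0$. By (F2) and Proposition \ref{liouville}, a subsequence of $(\tilde v_i-v_i)/N_i$ converges to an element of $\V$. Moreover, $|t+v_i|/B$ attains its maximum at some point $(x_i,t_i)$, and there $|t+v_i| \geq \frac12 N_iX^{2+\delta}$. If the points $x_i$ stay bounded, the limit is nonzero, since the interior estimates hold up to the final time $-\frac14$.

Suppose that $R_i:=|x_i| \to \infty$. We rescale by $\sigma_i=2\log R_i$ and put $n_i:=N_iR_i^\delta$. Denote the rescaled objects by a hat. Then
\[|t+\hat v_i| \leq n_i \, (R_i^{-2}+|x|^2)^{1+\frac\delta2} \quad \text{on } \hat\M_i \cap \{t \leq -\tfrac14 R_i^{-2}\}.\]
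Furthermore, $|\hat x_i|=1$ and $|\hat t_i+\hat v_i(\hat x_i)| \geq \frac12 n_i$. In particular, $n_i$ is bounded.

By (i), $\hat\M_i$ and $\hat v_i$ subconverge to Wulff cylinders. The arrival functions of these cylinders are homogeneous of degree $2$ and differ by $O(|x|^{2+\delta})$, so they coincide. Hence $\hat t_i+\hat v_i(\hat x_i) \to 0$, and $n_i \to 0$. The difference of the two arrival functions, divided by $n_i$, now converges away from the axis to an element of $\V$ bounded by $|x|^{2+\delta}$. This element must be $0$.

We apply Lemma \ref{maximum}. If the first alternative holds along a subsequence, then $|D\hat v_i(\hat x_i)| \geq c$. So $\hat x_i$ stays away from the axis, and $\hat t_i+\hat v_i(\hat x_i)=o(n_i)$. This is a contradiction.

If the second alternative holds, then $n_i \geq c \, |D\hat v_i(\hat x_i)|$. By (ii), both $\hat v_i$ and $\hat\M_i$ are then within $Cn_i$ of the same translated cylinder in the weighted norm. Proposition \ref{linearization} applies to each of them. The two limits agree away from the axis, and hence everywhere. Since the convergence is uniform up to the axis, we again obtain $\hat t_i+\hat v_i(\hat x_i)=o(n_i)$, a contradiction. This completes the proof of Proposition \ref{difference}.

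\section{Analysis of the neutral modes and proof of Proposition \ref{ode}}\label{neutral}

Let $\mathcal{P}$ be the space of functions $\sum_{k=0}^2 z^k s^{1-\frac k2} \psi_k(\theta)$ with smooth coefficients. The operator $s\LL$ acts triangularly on $\mathcal{P}$. Its diagonal entries are $\frac12(\Delta+2-k)$. By Lemma \ref{gap},
\[\mathcal{P} = \V_0 \oplus s\LL(\mathcal{P}).\]
Let $\Pi$ be the projection to $\V_0$. The coefficient of $\Phi$ in the projection is $\overline{\psi_2}$. If $A,V \in \V_0$, then $s \, Q(A,V) \in \mathcal{P}$.

\begin{lemma}\label{quadratic}
There is a function $U=\Phi+\Theta_{\bar p}$ such that $\Pi(s \, Q(A,V)) = \kappa \, a(A) \, a(V) \, U$ for all $A,V \in \V_0$.
\end{lemma}

\textbf{Proof.}
Let $V_\eps$ be a smooth family of neutral functions for the axes spanned by $\omega+\eps p$, with $V_0=V$. Its derivative $\dot V$ at $\eps=0$ lies in $\mathcal{P}$, and the derivative of $s$ is $-\Theta_p$. Differentiating the linearized equation gives $\LL\dot V=2Q(\Theta_p,V)$. Hence $\Pi(s \, Q(\Theta_p,V))=0$.

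It remains to consider $A=V=\Phi$. The coefficient of $z^2$ in $s \, Q(\Phi,\Phi)$ is $4s \, Q(z,z)$. By (\ref{Qzz}), this equals $2\D+\Delta\D$, whose mean value is $\kappa$. \\

We turn to Proposition \ref{ode}. We drop the index $i$ and use coordinates adapted to $\omega_i$, transferring $A$ and $V$ to that axis continuously. Note that $\LL(U\log s)=U/s$. By Lemma \ref{quadratic}, the equation $\LL V'=-Q(A,V)$ has a solution
\[V' = -\kappa \, a(A) \, a(V) \, U\log s+V'', \qquad V'' \in \mathcal{P}.\]
We define
\[u := v+N \, (\hat V+\alpha V'),\]
where $\hat V \in \V$ is chosen so that $u=\tilde v$ at the seven interpolation points. Then $\hat V \to V$. Let
\[Y:=X^2/s, \qquad W:=X^{2+4\delta} \, Y^6, \qquad \Omega:=\{X^{3\delta} \, Y^6 \leq \alpha^{-\frac32}\}.\]

\begin{lemma}\label{second.order}
The supremum $\lambda$ of $|t+u|/W$ over $\M \cap \{t \leq -\frac14, \, s>0\}$ is $o(\alpha N)$.
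\end{lemma}

\textbf{Proof.}
On $\Omega$, we have $X \leq C\alpha^{-\frac{1}{2\delta}}$ and $\alpha X^\delta Y \leq C\alpha^{\frac14}$. Hence $|v-s| \leq C\alpha X^\delta Y s=o(s)$ there. Likewise, $|t+s|=o(s)$ at points of $\M \cap \{t \leq -\frac14\}$ over $\Omega$, so these points have $s \geq \frac15$. On $\Omega \cap \{s \geq \frac18\}$, convexity and (F2) give
\[\alpha^{-1} |D^k(v-s)|+|D^k\hat V|+|D^kV'| \leq C s^{1-\frac k2} X^\delta Y.\]

Since $\F[v]=1$, we may expand
\[\F[u]-1 = \LL(u-v)+Q(u+v-2s,u-v)+O(\alpha^2 N X^{3\delta}Y^3).\]
The right hand side is $O(\alpha N X^{2\delta}Y^2)$ on this region. It is $o(\alpha N)$ on compact subsets of $\{s>0\}$, by the choice of $V'$. Therefore,
\begin{equation}\label{error}
|\F[u]-1| \leq o(\alpha N) \, W/s \qquad \text{on } \Omega \cap \{s \geq \tfrac18\}.
\end{equation}
The same estimates hold if the constant $\alpha^{-\frac32}$ in the definition of $\Omega$ is multiplied by any fixed number. Outside $\Omega$, the bound
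\[|t+u| \leq CNX^{2+\delta}+C\alpha NX^2(1+|\log s|)\]
gives $|t+u| \leq o(\alpha N) \, W$.

Suppose that $\lambda \geq c\alpha N$ along a subsequence. Then the supremum is attained at a point $(x,t)$ with $x \in \Omega$. This point is not at the initial time, since $|t| \leq CX^2 \leq C\alpha^{-1/\delta}$. Moreover, $\lambda W=|t+u|=o(s)$ there.

A direct calculation gives $\LL W=(-6+O(Y^{-\frac12})) \, W/s$. Since $|D^kW| \leq Cs^{-\frac k2}W$, we obtain from (\ref{error}) that
\[\F[u \pm \lambda W] = 1 \mp \big( 6+O(Y^{-\frac12})+o(1) \big) \, \lambda W/s\]
at $x$. By (F1), $Y(x)$ must be bounded.

If $x$ stays bounded, we use (F2), (\ref{error}), and interior estimates for linear equations with bounded right hand side. They show that a subsequence of $(\tilde v-u)/\lambda$ converges locally uniformly, up to the final time, to a nonzero solution of $\LL V_\infty=0$ with $|V_\infty| \leq W$. By Proposition \ref{liouville}, $V_\infty \in \V$. But $V_\infty$ vanishes at the seven interpolation points, a contradiction.

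If $R=|x| \to \infty$, we rescale by $\sigma=2\log R$. This is within a constant of the range allowed by the hypothesis, so the rescaled solutions converge to $\mathcal{C}_\omega$. Dividing the rescaled difference by $\lambda R^{4\delta}$, we obtain in the same way a nonzero element of $\V$ bounded by $|x|^{2+4\delta} (|x|^2/s)^6$. This is impossible, since the elements of $\V$ are sums of homogeneous functions of degree at most $2$. \\

By Lemma \ref{second.order}, $w=N(\hat V+\alpha V')+o(\alpha N)$ on compact subsets of $\{s>\frac14\}$. The function $\hat V^1-\hat V$ lies in $\V_+$. Since $V''$ is homogeneous of degree $2$, we have $(V')^1-V'=-\kappa \, a(A) \, a(V) \, U$. Applying $I_0$ to $w^1-w$ gives the assertion. This completes the proof of Proposition \ref{ode}.

\end{document}
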